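\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\cJ}{\mathcal J}\newcommand{\cG}{\mathcal G}\newcommand{\cC}{\mathcal C}\newcommand{\cA}{\mathcal A}
\newcommand{\op}{\mathrm{op}}\newcommand{\hs}{\mathrm{hs}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Kinetic limit of an FPUT chain]{On the wave turbulence theory for a deterministic Fermi--Pasta--Ulam--Tsingou chain -- Kinetic limit and equipartition of energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional {\it Fermi--Pasta--Ulam--Tsingou (FPUT) chain} with potential $r^2/2+\lambda U(r)$, where $U$ is an even polynomial whose Hermite expansion starts at order $14$ or higher. The dynamics is Hamiltonian, without noise, and the initial data are Gaussian and out of equilibrium. We prove that at times $t=\tau\lambda^{-2}$ the mean energies of the modes converge to the solution of the {\it nonlinear phonon Boltzmann equation}, on the whole lifespan of that solution. For a class of spectra at a fixed distance from equilibrium, we deduce {\it equipartition of energy}. Earlier derivations for FPUT chains stop at the power $2/3$ of the kinetic time. The classical $\alpha$ and $\beta$ chains do not satisfy our assumption on $U$.
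\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory predicts how a large system of weakly coupled waves shares its energy among its modes. It began with the work of Peierls \cite{Pei} on crystal vibrations. Its central object is the {\it wave kinetic equation}, known for lattices as the phonon Boltzmann equation. If $\lambda$ is the strength of the coupling, this equation should emerge in the {\it kinetic limit}, at times of order
\begin{equation}\label{Tkin}
T=\lambda^{-2}.
\end{equation}
For chains of oscillators it offers an explanation of the thermalization that Fermi, Pasta, Ulam and Tsingou \cite{FPU} looked for and did not observe.

In dimension three and higher the theory now has rigorous foundations. Lukkarinen--Spohn \cite{LS11} reached the time \eqref{Tkin} for equilibrium correlations of the lattice Schr\"odinger equation. Deng--Hani derived the nonlinear kinetic equation from the cubic Schr\"odinger equation, first for short kinetic times \cite{DH23} and then on its whole lifespan \cite{DHlong}.

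In dimension one, the available derivations stop at a smaller power of $T$. Vassilev \cite{Vas} reached $T^{5/8-}$ for the Majda--McLaughlin--Tabak model. After the work of Wu \cite{Wu} on a reduced model, Vassilev--Wu \cite{VW} reached $T^{2/3-}$ for the $\beta$-FPUT chain, and Deng--Ionescu--Pusateri \cite{DIP} found an obstruction to the diagram estimates beyond this exponent. On such time scales the spectrum has moved only by $o(1)$. The kinetic equation of the $\beta$ chain has been analyzed near equilibrium \cite{LS08,GLM24}, but the recent review \cite{GLM26} records that a derivation of the kinetic equation for oscillator chains is missing. At fixed energy per particle, the rigorous results on thermalization are lower bounds on the time it takes \cite{MBC,BCM}.

In this paper we reach the kinetic time, and all its multiples within the kinetic lifespan, for a class of FPUT chains
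\begin{equation}\label{Ham}
H=\sum_{x\in\Z/N\Z}\Big(\frac{p_x^2}{2}+V(r_x)\Big),\qquad V(r)=\frac{r^2}{2}+\lambda U(r),
\end{equation}
where $r_x$ is the stretch of the $x$-th spring. We first state the result informally. The precise statements are Theorems \ref{Main} and \ref{Equi}.

\begin{theorem}[Informal version of main result]
Let the energy per particle be one, and let $U$ be an even polynomial with no Hermite component of order $2,4,\dots,12$. For Gaussian initial data, the energy spectrum of \eqref{Ham} at time $\tau\lambda^{-2}$ converges to the solution of the phonon Boltzmann equation, for as long as this solution stays bounded. For suitable non-equilibrium data, the limit tends to equipartition as $\tau\to\infty$.
\end{theorem}

We know of no earlier derivation of a nonlinear kinetic equation at the kinetic time for a deterministic FPUT chain, and of no earlier proof of equipartition for such a chain at fixed energy per particle. The price is the assumption on $U$. It imposes six linear conditions, tied to the energy density, and it excludes cubic and quartic potentials. {\it The $\alpha$ and $\beta$ chains remain open.} We have not tried to optimize the number $14$.

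The proof has to meet three difficulties.

\begin{itemize}
\item[(i)] {\it Waves disperse slowly in dimension one.} We use the skeleton expansion of Wyld \cite{Wyl} and Martin--Siggia--Rose \cite{MSR}, in which lines are exact two-point functions. The assumption on $U$ gives most vertices many lines, and a multiscale power counting of the usual kind \cite{Riv}, based on two disjoint spanning trees, gains a power of $\lambda$ from each of them. However, two vertices can still combine into a quartic vertex of size $\lambda^2$, which is exactly marginal. We control these {\it pairs} by oscillation when they branch, and by causality when they form chains.

\item[(ii)] {\it We cannot sum the Duhamel series directly at long kinetic times.} We follow two copies of the chain, with the same data and complex couplings $\lambda z_1,\lambda z_2$. A truncation of their covariance is bounded and holomorphic near $[0,1]^2$. A conformal change of the coupling then produces an expansion whose terms decay geometrically. This way of resumming a series is familiar in physics \cite{BFPW} and in approximate counting \cite{Bar}. Here it replaces the time layers of \cite{DHlong}.

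\item[(iii)] {\it The approximate solution must be compared with the true one.} As in \cite{DH23}, we expand to logarithmic order and need a polynomial bound on the linearized flow. We obtain it without further diagrams, because the approximate flow is almost symplectic.
\end{itemize}

\section{Settings and main result}

\subsection{The FPUT chain}
The equations of motion are $\dot r_x=p_{x+1}-p_x$ and $\dot p_x=V'(r_x)-V'(r_{x-1})$. Put $u_{2x}=r_x$ and $u_{2x-1}=p_x$. Then $u=(u_n)_{n\in\Z/2N\Z}$ solves
\begin{equation}\label{Eq}
\dot u=D\big(u+\lambda P\,U'(u)\big),\qquad (Du)_n=u_{n+1}-u_{n-1},
\end{equation}
where $P$ is the projection onto even sites and $U'$ acts on each coordinate. Let $Z$ be a standard Gaussian variable and set $w_d=\E\,U^{(d)}(Z)$.

\medskip
{\bf Assumption (A) -- The potential.} {\it $U$ is an even polynomial of degree $m\ge14$ with positive leading coefficient, and $w_2=w_4=\dots=w_{12}=0$.}
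\medskip

An example is the Hermite polynomial $U=\mathrm{He}_{14}$. Any even polynomial of degree at least $14$ with positive leading coefficient satisfies (A) after its coefficients of $r^2,\dots,r^{12}$ are adjusted. The potential $V$ is convex for small $\lambda>0$, and solutions are global.

\subsection{The initial conditions}
Let $\T=\R/2\pi\Z$, with $d\theta$ of total mass one, and set
\[
\Omega(\theta)=2\sin\theta,\qquad \hat u(\theta)=(2N)^{-1/2}\sum_n u_ne^{-in\theta},\quad \theta\in\tfrac{\pi}{N}\Z .
\]
We identify a function on $\T$ with the Fourier multiplier that it defines. Thus $D=i\Omega$. For $0<\theta<\pi$, the quantity $|\hat u(\theta)|^2$ is the harmonic energy of a travelling mode of frequency $\Omega(\theta)$.

\medskip
{\bf Assumption (B) -- The initial data.} {\it The vector $u(0)$ is centered Gaussian with covariance the multiplier $e_0$, where $e_0\in H^1(\T)$ is even, strictly positive, and $\int e_0\,d\theta=1$.}
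\medskip

Equipartition corresponds to $e_0\equiv1$.

\subsection{Prediction from wave kinetic theory and main result}
For $n\in\Z$ and $t\in\R$, define
\[
\cJ_\phi(n,t)=\int_\T\phi(\theta)e^{i(n\theta+t\Omega(\theta))}d\theta,\qquad
\mathcal F f(\theta)=\frac12\sum_{n\in2\Z}\int_\R f(n,t)e^{-i(n\theta+t\Omega(\theta))}dt .
\]
Let $\Psi(y)=\sum_{d\ge14}w_d^2\,y^{d-1}/(d-1)!$. The phonon Boltzmann equation of the chain is
\begin{equation}\label{WKE}
\partial_\tau e=\Omega^2A[e]-\Omega B[e]\,e,\qquad A[e]=\mathcal F\Psi(\cJ_e),\quad B[e]=\mathcal F\big(\Psi'(\cJ_e)\cJ_\Omega\big).
\end{equation}
The sums and integrals converge absolutely by Lemma \ref{Coll}. Carrying them out gives the familiar form
\begin{multline}\label{WKE2}
\partial_\tau e=\pi^2\Omega\sum_d\frac{w_d^2}{(d-1)!}\int_{\T^{d-1}}\delta_\pi\Big(\theta-\sum\theta_j\Big)\,\delta\Big(\Omega-\sum\Omega_j\Big)\\
\times e\prod e_j\,\Big(\frac{\Omega}{e}-\sum\frac{\Omega_j}{e_j}\Big)\prod d\theta_j .
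\end{multline}
Here $\delta_\pi$ is the $\pi$-periodic delta function, $e_j=e(\theta_j)$ and $\Omega_j=\Omega(\theta_j)$. The wave action is $e/|\Omega|$.

\begin{proposition}\label{Life}
Under (A) and (B), equation \eqref{WKE} has a unique maximal solution $e\in C^1([0,\tau_{\max});H^1)$ with $e(0)=e_0$. It is even and positive, and $\int e\,d\theta=1$. If $\tau_{\max}<\infty$, then $\|e(\tau)\|_{L^2}$ is unbounded.
\end{proposition}

\begin{theorem}\label{Main}
Assume (A) and (B), and let $\tau_*<\tau_{\max}$. There is $c>0$, depending only on $m$, such that for all sufficiently small $\lambda$ and all $N$ with $\lambda^{-2}\le N\le\exp(\lambda^{-c})$,
\[
\sup_{0\le t\le\tau_*\lambda^{-2}}\ \max_{\theta\in\frac\pi N\Z}\ \Big|\E|\hat u(\theta,t)|^2-e(\lambda^2t,\theta)\Big|\le C\lambda^{3/5}.
\]
The constant $C$ depends only on $U$, $e_0$ and $\tau_*$.
\end{theorem}

Let $\mathcal K_M$ be the set of even $e\in C^1(\T)$ with $\int e\,d\theta=1$, $M^{-1}\le e\le M$ and $|\Omega e'|\le M$.

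\begin{theorem}\label{Equi}
Assume (A). For every $M\ge2$ there is $\eta>0$ with the following property. If $e_0\in\mathcal K_M$ and $\|e_0-1\|_{L^2}\le\eta$, then $\tau_{\max}=\infty$ and $e(\tau)\to1$ in $L^2$. Consequently, for $N=N(\lambda)$ as in Theorem \ref{Main},
\[
\lim_{\tau\to\infty}\ \lim_{\lambda\to0}\ \frac1{2N}\sum_\theta\Big(\E|\hat u(\theta,\tau\lambda^{-2})|^2-1\Big)^2=0 .
\]
\end{theorem}

The number $\eta$ does not depend on $\lambda$, and $M$ is arbitrary. For instance, a fixed narrow band of long waves may start with many times the mean energy.

Constants written $C$ or hidden in $\lesssim$ may depend on $U,e_0,\tau_*$, but not on $\lambda$, $N$ or the diagram under consideration. Constants $c_j,C_j$ depend only on $m$. We write $\la t\ra=1+|t|$.

\section{Duhamel expansions and Feynman diagrams}

\subsection{Duhamel expansions}
Replace $\lambda$ by $\lambda z$ in \eqref{Eq}. Iterating Duhamel's formula gives a formal series $u(z)=\sum_jz^ju_j$, in which $u_j(t)$ is a polynomial in $u(0)$ of degree at most $mj+1$. We consider two copies and their covariances
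\[
\cC^{ab}(t,t')=\E\,u(z_a;t)\,u(z_b;t')^\top,\qquad a,b\in\{1,2\},
\]
as formal series in $(z_1,z_2)$.

By Wick's theorem, $\cC^{ab}$ is a sum of diagrams with the following rules.
\begin{itemize}
\item A {\it vertex} of even degree $d$ has one output leg and $d-1$ ordered input legs. It carries a copy index $a$, an even site and a time, which are summed or integrated. Its weight is $\lambda z_aU^{(d)}(0)/(d-1)!$.
\item A line joining two inputs carries $e^{tD}e_0e^{-t'D}$.
\item A line from an output at time $s$ to an input at time $t$ is an {\it arrow}. It carries $\mathbf 1_{t>s}\,e^{(t-s)D}D$ and preserves the copy index. Two outputs are never joined.
\end{itemize}
The two observation points count as inputs. All diagrams are connected, since a component cannot have an odd number of legs. A diagram with a cycle of arrows vanishes, and we discard it. There are no symmetry factors, because the legs are ordered. We let $G^a$ be the corresponding sum of connected diagrams in which the second endpoint is an output.

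\subsection{Skeleton diagrams}
A {\it self-energy diagram} is a connected diagram with two distinguished free legs that stays connected when any one line is cut. The vertices carrying these legs are {\it external}, and they may coincide. We {\it close} the diagram by joining its free legs with a {\it marked edge}. All degrees are even, so every edge cut of the closed graph is even. The diagram is a {\it skeleton} if its closed graph has no cut of size two.

Let $\Sigma^a$ be the sum of the self-energy diagrams with one free output and one free input. Let $\Phi^{ab}$ be the sum of those with two free outputs. A diagram with two free inputs contains a cycle of arrows. If the external vertices coincide, the kernel contains a factor $\delta(t-t')$.

Cut a two-point diagram along all its bridges. By parity each bridge separates the endpoints, so we obtain a string of self-energy diagrams. Summing over strings gives $G^a(t,s)=\mathbf 1_{t>s}\,\cG^a(t,s)D$ and the {\it Dyson equations}
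\begin{align}
\cG^a(t,s)&=e^{(t-s)D}+\int_s^te^{(t-t_1)D}D\int_s^{t_1}\Sigma^a(t_1,t_2)\cG^a(t_2,s)\,dt_2\,dt_1,\label{Dy1}\\
\cC^{ab}(t,t')&=\cG^a(t,0)\,e_0\,\cG^b(t',0)^\top+\iint G^a(t,s)\Phi^{ab}(s,s')G^b(t',s')^\top ds\,ds'.\label{Dy2}
\end{align}

The next lemma is standard. A detailed treatment for quartic interactions is in \cite{LL}.

\begin{lemma}\label{Skel}
As formal series, $\Sigma^a$ and $\Phi^{ab}$ are the sums of the skeletons without loops (other than the marked edge), evaluated as follows. Lines carry $\cC$ and arrows carry $G$. A vertex of degree $d$ has weight $\lambda z_aw_d(\sigma^2)/(d-1)!$, where $\sigma^2$ is the diagonal entry of $\cC^{aa}$ at that vertex and
\begin{equation}\label{wd}
w_d(\sigma^2)=\E\,U^{(d)}(\sigma Z)=\sum_{j\ge0}w_{d+2j}\frac{(\sigma^2-1)^j}{2^jj!}.
\end{equation}
\end{lemma}

\begin{proof}
In a self-energy diagram, call a set of non-external vertices an {\it insertion} if exactly two lines leave it. Cut sizes are submodular, and every nontrivial cut of the closed graph has size at least two. Hence the union of two insertions that meet, or that are joined by a line, is an insertion. So the maximal insertions are disjoint and non-adjacent. Replacing each of them by a line gives a skeleton.

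Conversely, insert two-point diagrams into the lines of a skeleton. A set of non-external vertices that contains a vertex of the skeleton has at least four outgoing lines. So the inserted diagrams are exactly the maximal insertions. This bijection preserves weights.

Finally, $j$ loops can be added to a vertex of degree $d$ in $(d+2j-1)!/((d-1)!\,2^jj!)$ ways. Summing over $j$ gives \eqref{wd}.
\end{proof}

\subsection{The truncated equations}\label{Trunc}
Fix an integer $K\ge2$ and keep only the skeletons with at most $K$ vertices. Then \eqref{Dy1}--\eqref{Dy2} is a closed system of integral equations, which makes sense for complex $z_1,z_2$.

The system is causal. Indeed, the arrows lead from each vertex to an external one through increasing times, so $\Sigma(t,t')$ and $\Phi(t,t')$ involve only times up to $\max(t,t')$. To extend a solution from $[0,t_1]$ to $[0,t_1+\varepsilon]$, compute $\Sigma$ and $\Phi$ from a trial extension, solve the linear equation \eqref{Dy1}, and apply \eqref{Dy2}. The kernels depend on the extension only on a set of times of measure $O(\varepsilon)$. So this map is a contraction for small $\varepsilon$, depending only on $N,\lambda,K$ and on bounds for $z$ and the solution.

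Thus there is a unique continuous solution, which persists as long as it is bounded and is holomorphic in $(z_1,z_2)$. The equations determine its Taylor coefficients at $z=0$ recursively. Therefore {\it its coefficients of total order at most $K$ are those of the formal series}. From now on $\cG$ and $\cC$ denote this solution.

\section{Technical lemmata}

\subsection{Dispersive estimates}
The function $\cJ_1(n,t)$ is the Bessel function $J_{-n}(2t)$. We use the classical facts \cite{Wat} that
\begin{equation}\label{Bessel}
|\cJ_1(n,t)|\lesssim\min\big(\la t\ra^{-1/3},|n^2-4t^2|^{-1/4}\big),
\end{equation}
and that $\cJ_1$ decays exponentially in $|n|$ for $|n|\ge4|t|$.

\begin{lemma}\label{Disp}
The following estimates hold.
\begin{itemize}
\item[(a)] $\|\cJ_\phi(t)\|_{\ell^2}=\|\phi\|_{L^2}$, $\ \|n\cJ_\phi(t)\|_{\ell^2}\le\|\phi'\|_{L^2}+2|t|\|\phi\|_{L^2}$, and $\|\cJ_\phi(t)\|_{\ell^\infty}\lesssim\la t\ra^{-1/3}\|\phi\|_{H^1}$.
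\item[(b)] $\int_\R\|\cJ_\phi(t)\|_{\ell^\infty}^6dt\lesssim\|\phi\|_{L^2}^6$.
\item[(c)] If $\|\phi\|_{L^2}\le L$ and $\|\phi\|_{H^1}\le M$ with $M\ge1$, then $\|\cJ_\phi(t)\|_{\ell^\infty}\lesssim_L(M/\la t\ra)^{1/5}$.
\item[(d)] If $|\phi|+|\Omega\phi'|\le M$, then $|\cJ_\phi(n,t)|\lesssim M(1+|n|+|t|)^{-1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\cJ_\phi=\cJ_1*\check\phi$. Part (a) follows from Plancherel's theorem, \eqref{Bessel} and $\|\check\phi\|_{\ell^1}\lesssim\|\phi\|_{H^1}$. Part (b) follows from \eqref{Bessel} by the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality.

For (c) we may assume $|t|\ge M$. By \eqref{Bessel}, the $\ell^2$ norm of $\cJ_1(t)$ on an interval of length $R\ge1$ is $O((R/|t|)^{1/4})$. Splitting $\check\phi$ at $|n|=R$ gives the bound $CL(R/|t|)^{1/4}+M/R$. Take $R=M^{4/5}|t|^{1/5}$.

For (d), let $\varrho=1+|n|+|t|$, which we may assume large. Discard the $1/\varrho$-neighborhood of $\{0,\pi\}$. On the rest, $\phi$ has variation $O(M\log\varrho)$. The circle splits into boundedly many intervals on which the derivative of the phase is monotone and one of its first three derivatives has size $\gtrsim\varrho$. Van der Corput's lemma gives $O(M\varrho^{-1/3}\log\varrho)$.
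\end{proof}

\subsection{Collision operator estimates}
Let $\Psi_1(y)=\sum_{d\ge14}w_{d+2}w_d\,y^{d-1}/(d-1)!$, and define the complex damping rate
\[
\Lambda[e](\theta)=\frac{i\Omega(\theta)}2\sum_{n\in2\Z}\int_0^\infty\Big(\Psi'(\cJ_e)e^{-i(n\theta+t\Omega(\theta))}+\Psi_1(\cJ_e)\Big)\cJ_{i\Omega}\,dt .
\]
If $e$ is even, the substitution $(n,t)\to(-n,-t)$ shows that $A[e]$ is even, that $B[e]$ is odd, and that
\begin{equation}\label{LB}
\Lambda[e](\theta)+\Lambda[e](-\theta)=-\Omega B[e](\theta).
\end{equation}
If $e$ is also real, then $A[e]$ and $B[e]$ are real and $\Lambda[e](-\theta)=\overline{\Lambda[e](\theta)}$.

\begin{lemma}\label{Coll}
The maps $A,B,\Lambda$ are continuous polynomials from complex-valued $H^1$ to $C^1$. If $\|e\|_{L^2}\le L$, then
\[
\|A[e]\|_{L^\infty}+\|B[e]\|_{L^\infty}\lesssim_L1,\qquad \|A[e]\|_{C^1}+\|B[e]\|_{C^1}\lesssim_L1+\|e\|_{H^1}.
\]
\end{lemma}

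\begin{proof}
Each term contains at least $13$ factors $\cJ_\phi$. For the first bound, put two factors in $\ell^2$ and apply Lemma \ref{Disp}(b) to six others. A derivative in $\theta$ produces a weight $O(|n|+|t|)$. Let $M\ge1$ bound the $H^1$ norms. By (a), two factors and the weight contribute $O(M+|t|)$. By (c), five further factors contribute $O(\min(1,M/\la t\ra))$. The product is $O(M)$, and (b) applies to six of the remaining factors. The same estimate bounds the associated multilinear maps.
\end{proof}

Inserting $e^{-\varepsilon t^2}$ in the time integrals replaces the energy delta function in \eqref{WKE2} by a Gaussian. Letting $\varepsilon\to0$, we see that $A[e]\ge0$ if $e\ge0$. In the same way, the formula
\[
\int\prod_{j=1}^d\phi_j(\theta_j)\,d\nu_d=\sum_{n\in2\Z}\int_\R\prod_{j=1}^d\cJ_{\phi_j}\,dt,\qquad \phi_j\in C(\T),\quad d\ge14,
\]
defines a finite positive symmetric measure $\nu_d$ on $\T^d$. It is carried by the resonant set $\{\sum\theta_j\in\pi\Z,\ \sum\Omega_j=0\}$. By the coarea formula, its support contains every {\it regular} point of this set, meaning a point at which the $\cos\theta_j$ are not all equal. For even continuous $\chi$ and even positive $e$, expanding the two sums on the right shows that
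\begin{equation}\label{Weak}
\int\chi\,\big(\Omega^2A[e]-\Omega B[e]e\big)d\theta=\sum_d\frac{w_d^2}{2\,d!}\int\Big(\sum\Omega_j\chi_j\Big)\Big(\sum\frac{\Omega_j}{e_j}\Big)\prod e_j\,d\nu_d .
\end{equation}
The diagonal terms give the gain part, and the others give the loss part.

\begin{proof}[Proof of Proposition \ref{Life}]
By Lemma \ref{Coll}, \eqref{WKE} is a polynomial ordinary differential equation in $H^1$, and it preserves real even functions. Freeze $B[e(\tau)]$ along the solution and solve for the gain term by Picard iteration in Duhamel form. The iterates are nonnegative and converge to the solution on short intervals. So $e\ge e_0\exp(-\int\Omega B)>0$. Taking $\chi=1$ in \eqref{Weak} gives conservation of $\int e$. While $\|e\|_{L^2}\le L$, Lemma \ref{Coll} gives $\|\partial_\tau e\|_{H^1}\lesssim_L1+\|e\|_{H^1}$, which excludes blow-up.
\end{proof}

\subsection{The kinetic equation for two copies}
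For $a,b\in\{1,2\}$, consider
\begin{equation}\label{Two}
\partial_\tau e^{ab}=\Big(z_a^2\Lambda[e^{aa}](\theta)+z_b^2\Lambda[e^{bb}](-\theta)\Big)e^{ab}+z_az_b\,\Omega^2A[e^{ab}],\qquad e^{ab}(0)=e_0 .
\end{equation}

\begin{lemma}\label{TwoL}
There is a bounded convex open set $\mathcal O\subset\mathbb C$, symmetric about the real axis and containing $[0,1]$, such that \eqref{Two} has a solution on $[0,\tau_*]$ for all $z\in\mathcal O^2$. It is bounded in $C^1([0,\tau_*];H^1)$, uniformly in $z$. Moreover $e^{ba}(\theta)=e^{ab}(-\theta)$ and $\int e^{aa}d\theta=1$, and $e^{ab}=e$ when $z=(1,1)$.
\end{lemma}

\begin{proof}
The symmetry follows from uniqueness. Let first $z\in[0,1]^2$. By \eqref{LB}, $e^{aa}(\tau)=e(z_a^2\tau)$. The matrix $\mathsf E=(e^{ab})$ is Hermitian and solves
\[
\partial_\tau\mathsf E=\mathsf L\mathsf E+\mathsf E\mathsf L^*+\Omega^2\,\mathsf ZA[\mathsf E]\mathsf Z,\qquad \mathsf L=\mathrm{diag}\big(z_a^2\Lambda[e^{aa}]\big),\quad \mathsf Z=\mathrm{diag}(z_a),
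\]
where $A$ acts entrywise. Now $A[\mathsf E](\theta)$ is a limit of positive superpositions of entrywise products of matrices $\mathsf E(\theta_j)$. By Schur's product theorem it is positive semidefinite if $\mathsf E$ is. The Picard argument above therefore shows that $\mathsf E\ge0$.

Hence $|e^{12}|^2\le e^{11}e^{22}$ is bounded. By Lemma \ref{Coll}, $\|\partial_\tau e^{12}\|_{H^1}\lesssim1+\|e^{12}\|_{H^1}$, so the solution exists up to $\tau_*$. Solutions of polynomial equations in a Banach space exist for an open set of parameters and depend holomorphically on them. Compactness of $[0,1]^2$ gives $\mathcal O$. The identity $\int e^{aa}=1$ extends from real $z$ by analyticity.
\end{proof}

\subsection{Reference propagators}
From now on $z\in\mathcal O^2$, $N\ge T$, and all times lie in $[0,\tau_*T]$. For $t\ge s$, define multipliers on the ring by
\begin{equation}\label{Ref}
\begin{aligned}
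\bar\cG^a(t,s)&=\exp\Big((t-s)D+z_a^2\int_{\lambda^2s}^{\lambda^2t}\Lambda[e^{aa}(\tau)]\,d\tau\Big),\\
\bar\cC^{ab}(t,s)&=\bar\cG^a(t,s)\,e^{ab}(\lambda^2s)=\bar\cC^{ba}(s,t)^\top,
\end{aligned}
\end{equation}
and put $\bar G^a=\mathbf 1_{t>s}\bar\cG^aD$. We call $\bar\cC$ and $\bar G$ the {\it reference lines}. Apart from the cutoff $\mathbf 1_{t>s}$, each has the form $e^{i(t-s)\Omega}\mu(\lambda^2t,\lambda^2s)$, where $\mu$ is bounded and Lipschitz with values in $H^1$.

The kernel of $\phi e^{is\Omega}$ on the ring is the periodization of $\cJ_\phi(\cdot,s)$. Since $|s|\le\tau_*N$, only boundedly many periods of $\cJ_1$ contribute more than an exponentially small tail. So the entries of the reference lines are $O(\la t-s\ra^{-1/3})$. Also, by Lemma \ref{Disp}(a),
\begin{equation}\label{Per}
\sum_{|n|\ge N}|\cJ_\phi(n,s)|\lesssim\lambda\la s\ra\|\phi\|_{H^1}.
\end{equation}
In particular the diagonal entries of $\bar\cC^{aa}(t,t)$ are $1+O(\lambda)$.

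All our matrices commute with the shift by two sites. We use the operator norm $\|\cdot\|_\op$ and the norm $\|X\|_\hs=(N^{-1}\mathrm{tr}\,XX^*)^{1/2}$. The latter dominates the $\ell^2$ norm of each row, and $\|X\|_\hs\le\sqrt2\|X\|_\op$. For $*\in\{\op,\hs\}$ and $t_*\le\tau_*T$, set
\begin{gather*}
\delta_*(t_*)=\sup_{t,s\le t_*}\big(\|\cG-\bar\cG\|_*+\|\cC-\bar\cC\|_*\big)(t,s),\\
\tn{\Sigma}_*=\int_0^{t_*}\!\!\int_0^{t_*}\|\Sigma(t,t')\|_*\,dt\,dt',
\end{gather*}
with a maximum over copy indices.

We next write down the skeletons with two vertices, evaluated with the reference lines and the weights $w_d$. For space-time points $X,Y$ with even sites, their sums are
\begin{equation}\label{Sun}
\begin{aligned}
\bar\Phi^{ab}(X,Y)&=\lambda^2z_az_b\,\Psi\big(\bar\cC^{ab}(X,Y)\big),\\
\bar\Sigma^a(X,Y)&=\lambda^2z_a^2\,\Psi'\big(\bar\cC^{aa}(X,Y)\big)\bar G^a(X,Y)\\
&\quad+\lambda^2z_a^2\,\delta(X-Y)\int\Psi_1\big(\bar\cC^{aa}(X,Y')\big)\bar G^a(X,Y')\,dY'.
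\end{aligned}
\end{equation}
The last term comes from the diagrams in which both free legs sit at the same vertex.

\begin{lemma}\label{Cons}
Suppose that $(\cG,\cC)$ solves \eqref{Dy1}--\eqref{Dy2} on $[0,t_*]$ with kernels satisfying $\tn\Sigma_\op+\tn\Phi_\op\lesssim1$. Then
\[
\delta_*(t_*)\lesssim\lambda+\tn{\Sigma-\bar\Sigma}_*+\tn{\Phi-\bar\Phi}_* .
\]
\end{lemma}

\begin{proof}
A product of at least $13$ lines with time difference $s$ has $\ell^1$ norm $O(\la s\ra^{-11/3})$. So $\tn{\bar\Sigma}_\op+\tn{\bar\Phi}_\op\lesssim1$. By Gronwall's inequality it suffices to show that $(\bar\cG,\bar\cC)$ solves \eqref{Dy1}--\eqref{Dy2} with kernels $\bar\Sigma,\bar\Phi$, up to $O(\lambda)$ in operator norm.

Write $P=(1+\Pi)/2$, where $\Pi$ is multiplication by $(-1)^n$. It shifts $\theta$ by $\pi$, so $\Pi D=-D\Pi$. Let $S(\tau,s)$ be the multiplier
\[
S(\tau,s)=\sum_{n\in2\Z}\Psi'(\cJ_{e^{aa}(\tau)})\cJ_{i\Omega}(n,s)\,e^{-in\theta}.
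\]
Freeze the slow variables at $\lambda^2t$ and use \eqref{Per}. The first term of $\bar\Sigma^a(t,t-s)$ becomes $\lambda^2z_a^2S(\lambda^2t,s)P+O(\lambda^3\la s\ra^{-8/3})$. The last term of \eqref{Sun} is treated in the same way. Also $\bar\cG^a(t',s)=e^{(t'-t)D}\bar\cG^a(t,s)+O(\lambda^2|t-t'|)$. Hence
\begin{multline*}
D\int_s^t\bar\Sigma^a(t,t')\bar\cG^a(t',s)\,dt'=\lambda^2z_a^2\big(\Lambda[e^{aa}(\lambda^2t)]+D\Lambda^\sharp(\lambda^2t)\Pi\big)\bar\cG^a(t,s)\\
+O\big(\lambda^3+\lambda^2\la t-s\ra^{-2}\big),
\end{multline*}
where $\Lambda^\sharp$ is a bounded multiplier, Lipschitz in its argument.

Insert this in \eqref{Dy1}. The $\Lambda$ term reproduces \eqref{Ref}, and the error terms give $O(\lambda)$. The $\Pi$ term is $\lambda^2$ times the integral of $\Omega e^{-2i\Omega t_1}$ against a function of bounded variation in $t_1$. After an integration by parts it is $O(\lambda^2)$.

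For \eqref{Dy2}, let $t\ge t'$. We integrate first in $s$, freezing the slow variables at $\lambda^2s'$. Up to $O(\lambda)$, the double integral becomes
\[
\lambda^2z_az_b\int_0^{t'}\bar\cG^a(t,s')\,D\,A[e^{ab}(\lambda^2s')]\,(1+\Pi)D^\top\bar\cG^b(t',s')^\top ds' .
\]
The $\Pi$ term is again $O(\lambda^2)$. Since $DD^\top=\Omega^2$, Duhamel's formula for \eqref{Two} shows that the remaining terms of \eqref{Dy2} add up to $\bar\cC^{ab}(t,t')$. The case $t<t'$ follows by transposition.
\end{proof}

\section{Graph estimates}

In this section we assume that
\begin{equation}\label{Boot}
\delta_\op(t_*)\le\lambda^{1/2},\qquad\delta_\hs(t_*)\le\lambda^{3/4}=T^{-3/8}.
\end{equation}
Then every line is bounded in both norms, and its entries are $O(\la t-s\ra^{-1/3})$. Also $|\sigma^2-1|\lesssim T^{-3/8}$. By \eqref{wd} and (A), a vertex $v$ of degree $d$ has weight $O(T^{-\mu_v})$, where
\begin{equation}\label{mu}
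\mu_v=\tfrac12+\tfrac3{16}(14-d)_+ .
\end{equation}

\begin{proposition}[The dominance of two-vertex diagrams]\label{Dom}
There is $c_1>0$ with the following property. If $K\le T^{c_1}$, $\lambda$ is small and \eqref{Boot} holds, then the sum $\Sigma_{\ge3}$ of the skeletons with $3\le k\le K$ vertices satisfies
\[
\tn{\Sigma_{\ge3}}_\hs\lesssim\lambda^{9/10},\qquad\tn{\Sigma_{\ge3}}_\op\lesssim\lambda^{3/5},\qquad\sup_{t,t'}\|\Sigma_{\ge3}(t,t')\|_\op\lesssim1 .
\]
The same bounds hold for $\Phi$.
\end{proposition}

For a term containing $\delta(t-t')$, the supremum refers to the coefficient of the delta function. We prove the proposition by giving three different bounds for each skeleton and taking their geometric mean.

\subsection{Pairs and chains}
Fix a skeleton with $k\ge3$ vertices. Let $\Gamma$ be its closed graph, which is $4$-edge-connected. Degrees and cuts include the marked edge. Let $\cA_\op$ and $\cA_\hs$ be the norms $\tn\cdot_\op$ and $\tn\cdot_\hs$ of its value.

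Restricted to even sites, lines are convolution kernels on $\Z/N\Z$. We compute norms by duality. For $\cA_\op$ we put a plane wave on the marked edge. For $\cA_\hs$ we put there a kernel of unit $\ell^2$ norm. We then sum over the sites of all vertices but one.

A {\it pair} is a set of two vertices, both of degree at least $14$, with exactly four outgoing edges. Its two vertices are joined by at least $11$ unmarked lines, so distinct pairs are disjoint. If $s$ is the time difference inside a pair, the product of these lines has $\ell^1$ norm $O(\la s\ra^{-3})$.

Collapse each pair to one node. This gives a $4$-edge-connected graph $\Gamma'$ with $p$ {\it pair nodes} and $q$ {\it single nodes}. The time of a pair node is the time of one of its vertices, which we choose to be external if possible.

A pair node is {\it serial} if it contains no external vertex and has exactly two distinct neighbors. The serial nodes form disjoint paths, which we call {\it chains}, with lengths $\ell_1,\ell_2,\dots$. Let $h\ge\max(q,1)$ be the number of non-serial nodes. There are at most $mh$ chains, and $k\le2h+2\sum\ell_j$.

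We use the following theorem of Nash-Williams and Tutte; see \cite[Chapter 51]{Sch}. In a multigraph with $n$ nodes, the unions of two forests are the independent sets of a matroid, whose rank function is
\begin{equation}\label{NW}
\mathrm{rk}(F)=\min_{\mathcal P}\big\{e_F(\mathcal P)+2(n-|\mathcal P|)\big\}.
\end{equation}
Here $\mathcal P$ runs over the partitions of the nodes, and $e_F(\mathcal P)$ counts the edges of $F$ between different parts. In particular $\Gamma'$ has two edge-disjoint spanning trees, even after the marked edge is deleted.

Let $\mathcal B$ be a union of two such trees, avoiding the marked edge in the case of $\cA_\op$. Complete each tree by one line inside each pair, and apply the Cauchy--Schwarz inequality to the two resulting spanning trees of $\Gamma$. At fixed times, the sum over sites is at most
\begin{equation}\label{CS}
C^k\,T^{-\mu}\prod_{\text{pairs}}\la s\ra^{-5/3}\prod_{e\notin\mathcal B}\la t_e\ra^{-1/3},\qquad\mu=\sum_v\mu_v\ge\frac k2 .
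\end{equation}
The last product is over the unmarked edges of $\Gamma'$, and $t_e$ is the difference of the times of the two nodes. Each pair has spent $\la s\ra^{4/3}$ to replace the times of its vertices by the time of its node.

\subsection{First type of diagram estimates: causality}

\begin{lemma}\label{G1}
$\cA_\hs+\cA_\op\le C^k\,T^{q/2}\prod_j\big(\lfloor\ell_j/2\rfloor!\big)^{-1}$.
\end{lemma}

\begin{proof}
Drop the last product in \eqref{CS}. Starting at a middle node of a chain of length $\ell$, follow the arrows to an external vertex. This path visits at least $\ell/2$ nodes of the chain, and time increases along it. Use vertices of the path to define the times of these nodes. The node times then fill a volume at most $C^kT^{p+q}\prod_j(\lfloor\ell_j/2\rfloor!)^{-1}$. Finally, $\mu\ge p+q/2$.
\end{proof}

\subsection{Second type of diagram estimates: dispersion}
Put $\beta_\hs=\max(\frac12,\frac q6)$ and $\beta_\op=\max(\frac13,\frac q6)$.

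\begin{lemma}\label{G2}
$\cA_*\le C^k\,T^{-0.96\beta_*}$ for $*\in\{\op,\hs\}$.
\end{lemma}

\begin{proof}
Let $I=100$. For $1\le i\le I$, call an unmarked edge of $\Gamma'$ {\it $i$-long} if $|t_e|>T^{(i-1)/I}$. Split the domain of node times into at most $C^k$ sectors in which these sets of edges are fixed. Fix one sector.

Let $\kappa_i$ be the number of components of the graph formed by the unmarked edges that are not $i$-long. A minimal spanning tree contains $\kappa_i-1$ edges that are $i$-long. Integrating along this tree, we see that the sector has volume at most
\[
C^k\,T^{1+\frac1I\sum_i(\kappa_i-1)} .
\]

Let $F_i$ consist of the unmarked edges that are not $i$-long. In the case of $\cA_\hs$, add the marked edge to $F_i$. In the case of $\cA_\op$, delete it from the graph. Choose the basis $\mathcal B$ greedily, so that $|\mathcal B\cap F_i|=\mathrm{rk}(F_i)$ for all $i$. Let $X_i$ be the number of $i$-long edges outside $\mathcal B$. The last product in \eqref{CS} is at most $T^{-\frac1{3I}\sum_{i\ge2}X_i}$.

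We claim that
\begin{equation}\label{Level}
\kappa_i-1-\tfrac13X_i-\mu\le-1-\beta_*,\qquad i\ge2 .
\end{equation}
Let $\mathcal P$ attain the minimum in \eqref{NW} for $F_i$. No part can be split along fewer than two edges of $F_i$, since this would lower the minimum. So each part is connected by unmarked edges of $F_i$, and $\kappa_i\le|\mathcal P|$. If $|\mathcal P|=1$, the left side of \eqref{Level} is at most $-k/2\le-1-k/6$, and the claim follows from $k\ge\max(3,q)$.

Suppose that $|\mathcal P|\ge2$. Let $\partial Q\ge4$ be the number of edges of $\Gamma'$ leaving a part $Q$. Put $\iota=0$ for $\cA_\hs$ and $\iota=1$ for $\cA_\op$. The number of $i$-long edges in $\mathcal B$ is $2(p+q-1)-\mathrm{rk}(F_i)$. So \eqref{NW} gives
\[
X_i\ge\tfrac12\sum_Q\partial Q-\iota-2(|\mathcal P|-1),
\]
and therefore
\[
\kappa_i-1-\tfrac13X_i\le\sum_Q\Big(1-\frac{\partial Q-4}6\Big)-\frac53+\frac\iota3 .
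\]
Let $q_Q$ be the number of single nodes in $Q$, and let $\mu_Q$ be the sum of $\mu_v$ over the vertices of $Q$. It remains to check that
\begin{equation}\label{Part}
1-\frac{\partial Q-4}6\le\mu_Q-\frac{q_Q}6 .
\end{equation}
The left side is at most $1$. There are three cases.
\begin{itemize}
\item $Q$ contains a pair, or at least three single nodes. Then the right side is at least $1$.
\item $Q$ consists of two single nodes. If $\partial Q\ge6$, the left side is at most $2/3$ and the right side is at least $2/3$. If $\partial Q=4$, one of the vertices has degree at most $12$, because $Q$ is not a pair. By \eqref{mu} the right side is then at least $25/24$.
\item $Q$ is one single node, of degree $d$. If $d\ge12$, then $\partial Q\ge d-2\ge10$ and the left side is at most $0$. If $d\le10$, the right side is at least $13/12$.
\end{itemize}
This proves \eqref{Level}.

For $i=1$ we use $\kappa_1-1-\mu\le-1+q/2$. Since $q\le6\beta_*$, the total exponent of $T$ is at most
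\[
1+\frac1I\Big(-1+\frac q2\Big)+\frac{I-1}I(-1-\beta_*)\le-\Big(1-\frac4I\Big)\beta_* .\qedhere
\]
\end{proof}

\subsection{Third type of diagram estimates: oscillation}

\begin{lemma}\label{G3}
$\cA_\hs+\cA_\op\le C^k\,T^{C_2(q+1)-c_2h}$.
\end{lemma}

\begin{proof}
{\it Step 1: choice of nodes.} Delete the marked edge from $\Gamma'$ and merge parallel edges. The resulting graph is connected and has degrees at most $m$. At least $h-q-2$ of its nodes have degree different from two.

It has a spanning tree with at least $c_3(h-q-2)$ leaves. This is clear if half of these nodes have degree one. Otherwise, choose a fixed fraction of the nodes of degree at least three, at mutual distance at least three. Their stars are disjoint, so they extend to a spanning tree, and a tree has more leaves than branching nodes.

Discard the leaves that are single or contain an external vertex, and keep a fifth of the others, pairwise non-adjacent. We obtain a set $\mathcal S$ of pair nodes with
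\[
|\mathcal S|\ge c_4h-C_4(q+1).
\]
Its removal leaves the graph connected.

{\it Step 2: independence of momenta.} Fix the external momentum and pass to Fourier variables. The value of the diagram is an average over momenta on the unmarked edges of $\Gamma'$, subject to conservation at each node. Each such edge contributes a bounded symbol. Each pair contributes the Fourier transform of the product of its inner lines, which is $O(\la s\ra^{-3})$.

Any choice of momenta at the nodes of $\mathcal S$ that obeys conservation there extends to the whole graph, because the rest of the graph is connected. So the quadruples of momenta at these nodes are independent, and each is uniform subject to its conservation law. Write them as $2\theta_1,\dots,2\theta_4$, with $\theta_j\in\frac\pi N\Z$ and $\sum\theta_j\in\pi\Z$.

{\it Step 3: time integration.} Fix the momenta, the inner time differences, and the times of the nodes outside $\mathcal S$. The integrals over the times of the nodes in $\mathcal S$ factorize, since these nodes are not adjacent.

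In one such integral, replace all lines by reference lines and $w_d(\sigma^2)$ by $w_d$. By \eqref{Boot} the error is $O(\lambda^2T\lambda^{1/2}\la s\ra^{-3})$. The symbol on even sites of a reference line is the average of its values at $\theta_j$ and $\theta_j+\pi$. So the new integrand is a sum of terms $\lambda^2e^{it\sum\pm\Omega(\theta_j)}f(t)$, where the supremum and the total variation of $f$ are $O(\la s\ra^{-3})$. After an integration by parts, the integral is at most
\[
C\la s\ra^{-3}\Big(\lambda^{1/2}+\sum_\pm\min\Big(1,\ T^{-1}\Big|\sum_j\pm\Omega(\theta_j)\Big|^{-1}\Big)\Big).
\]
On each component of $\{\sum\theta_j\in\pi\Z\}$, the function $\sum\pm\Omega(\theta_j)$ is a nonzero trigonometric polynomial. So the proportion of grid points where its modulus is at most $\varepsilon$ is $O((\varepsilon+1/N)^{c_5})$. Taking $\varepsilon=T^{-1/2}$, we see that the average of the last display is $O(\la s\ra^{-3}T^{-c_6})$.

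Each other pair node contributes $O(1)$, and each single node contributes $O(T^{1/2})$. Hence $\cA_\op\le C^kT^{q/2-c_6|\mathcal S|}$. Finally, $\cA_\hs\le\sqrt2\cA_\op$.
\end{proof}

\subsection{Summation of the diagrams}

\begin{proof}[Proof of Proposition \ref{Dom}]
Multiply the bounds of Lemmas \ref{G1}, \ref{G2} and \ref{G3}, raised to the powers $\vartheta$, $1-2\vartheta$ and $\vartheta$. Since $q+1\le9\beta_*$, we can fix $\vartheta>0$, depending only on $m$, so that
\[
\cA_*\le C^k\,T^{-0.9\beta_*}\,T^{-\vartheta c_2h}\prod_j\big(\lfloor\ell_j/2\rfloor!\big)^{-\vartheta}.
\]
Here $T^{-0.9\beta_\hs}\le\lambda^{9/10}$ and $T^{-0.9\beta_\op}\le\lambda^{3/5}$.

We now count the skeletons with given $h$ and $(\ell_j)$. A chain of length $\ell$ can be built in $C^\ell$ ways. The non-serial nodes can be chosen in $C^h$ ways. It then remains to match $O(h)$ legs. So there are at most $C^{h+\sum\ell_j}h^{C_7h}$ such skeletons. The series $\sum_\ell C^\ell(\lfloor\ell/2\rfloor!)^{-\vartheta}$ converges, and there are at most $mh$ chains. We are left with
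\[
\sum_{h=1}^K\big(Ch^{C_7}T^{-\vartheta c_2}\big)^h\lesssim1,
\]
which holds for small $\lambda$ if $c_1=\vartheta c_2/(2C_7)$.

For the supremum, fix the times of the external vertices in the three proofs above. These vertices lie neither in a chain nor in $\mathcal S$. So we only omit integrations whose contribution was estimated by a factor at least one, and the three bounds for $\cA_\op$ remain valid.
\end{proof}

\section{The proof of the main theorem}

Let $J=\lceil A_0\log N\rceil$ and $K=2J$, where the constant $A_0$ is chosen in Step 4. Take $c=c_1$. For small $\lambda$ we then have $K\le T^{c_1}$ and $J\le N$.

\medskip
{\it Step 1: the truncated equations.} We show that, for all $z\in\mathcal O^2$, the solution of Section \ref{Trunc} exists up to time $\tau_*T$ and satisfies
\begin{equation}\label{Close}
\delta_\op\lesssim\lambda^{3/5},\qquad\delta_\hs\lesssim\lambda^{9/10}.
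\end{equation}
Assume \eqref{Boot} on $[0,t_*]$. It holds at $t_*=0$. Proposition \ref{Dom} handles the skeletons with at least three vertices. The skeleton with one vertex has degree two, and by \eqref{mu} its norm $\tn\cdot_\op$ is $O(T^{-7/4})$.

A skeleton with two vertices has degrees $(d,d)$ and $d-1$ lines, or degrees $(d+2,d)$ and $d$ lines, where $d\ge4$. If $d\le10$, its weights are $O(\lambda^2T^{-9/8})$, and the product of its lines has $\ell^1$ norm $O(\la s\ra^{-1/3})$. So its norm $\tn\cdot_\op$ is $O(T^{2/3-9/8})=O(\lambda^{11/12})$.

If $d\ge12$, there are at least $11$ lines. We replace the weights and the lines by their reference values one at a time, and estimate each difference of lines in $\ell^2$. The remaining lines leave a factor $\la s\ra^{-3}$. So these diagrams differ from \eqref{Sun} by $O(\lambda+\lambda^2\int_0^{t_*}\delta_\hs)$ in the norm $\tn\cdot_\op$.

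Lemma \ref{Cons} now gives
\[
\delta_\hs(t_*)\lesssim\lambda^{9/10}+\lambda^2\int_0^{t_*}\delta_\hs,\qquad\delta_\op(t_*)\lesssim\lambda^{3/5}+\lambda^2\int_0^{t_*}\delta_\hs .
\]
Gronwall's inequality yields \eqref{Close}, which improves \eqref{Boot}. The claim follows by continuity.

We have also shown that the kernels $\Sigma$ and $\Phi$ are pointwise $O(1)$ in operator norm. Then \eqref{Dy1} gives $\|\partial_t\cG\|_\op\lesssim T$, so that $\int\|G(t,s)-G(t',s)\|_\op\,ds\lesssim T^2|t-t'|$. By \eqref{Dy2},
\begin{equation}\label{Inc}
\big\|\cC^{12}(t,t)-\cC^{12}(t,t')-\cC^{12}(t',t)+\cC^{12}(t',t')\big\|_\op\lesssim T^4|t-t'|^2 .
\end{equation}

\medskip
{\it Step 2: a conformal change of the coupling.} The Riemann map of $\mathcal O$ that fixes $0$, with positive derivative there, has real coefficients. After rescaling it, we obtain $R>1$ and a holomorphic map $\varphi:\{|\zeta|<R\}\to\mathcal O$ with real coefficients, such that $\varphi(0)=0$ and $\varphi(1)=1$. Re-expand the formal solution as
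\[
u(\varphi(\zeta))=\sum_j\zeta^jv_j .
\]
Each $v_j(t)$ is a real polynomial in $u(0)$ of degree at most $mj+1$.

By Section \ref{Trunc}, for $i,j\le J$ the matrix $\E\,v_i(t)v_j(t')^\top$ is the coefficient of $\zeta_1^i\zeta_2^j$ in $\cC^{12}(t,t')$, evaluated at $z_a=\varphi(\zeta_a)$. Cauchy's estimates, with \eqref{Close} and \eqref{Inc}, give
\begin{equation}\label{Geo}
\E|v_j(t)|^2\lesssim NR^{-2j},\qquad\E|\dot v_j(t)|^2\lesssim NT^4R^{-2j},\qquad j\le J,
\end{equation}
where $|\cdot|$ is the Euclidean norm.

A polynomial $f$ of degree $n$ in the Gaussian vector $u(0)$ satisfies $\E|\nabla f|^2\le n\,\E|f|^2/\min e_0$. Also $\sup_t|f|^2\le|f(0)|^2+2\int|f||\dot f|$. So Markov's inequality shows that, for any $A_1\ge7$, there is an event $\mathcal E$ with $\mathbb P(\mathcal E^c)\lesssim N^{-A_1}$ on which
\[
|v_j(t)|+|\nabla v_j(t)|\le N^{A_1}R^{-j}\qquad\text{for all }j\le J\text{ and }t\le\tau_*T .
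\]

\medskip
{\it Step 3: comparison with the true solution.} In this step the exponents $C$ may depend on $A_1$, but not on $A_0$. Let $\mathsf u=\sum_{j\le J}v_j$. Then $\mathsf u(0)=u(0)$, and
\[
\dot{\mathsf u}=D\big(\mathsf u+\lambda PU'(\mathsf u)\big)+\rho .
\]
Here $-\rho$ is the sum, at $\zeta=1$, of the terms of order greater than $J$ in $\lambda\varphi(\zeta)DPU'(\sum_{j\le J}\zeta^jv_j)$. The coefficients of $\varphi$ are $O(R^{-j})$. So on $\mathcal E$ we have
\[
|\rho|+|\nabla\rho|\le N^CR^{-J}.
\]

The Jacobian $\mathsf M=\nabla\mathsf u$ satisfies
\[
|\mathsf M|\le N^C,\qquad\dot{\mathsf M}=D\mathsf H\mathsf M+\nabla\rho,\qquad\mathsf M(0)=1,
\]
where $\mathsf H=1+\lambda P\,\mathrm{diag}\,U''(\mathsf u)$ is symmetric. Let $W$ be the range of $D$. It contains $\rho$ and $u-\mathsf u$, and $\mathsf M$ maps $W$ to itself. On $W$ the skew-symmetric operator $D$ is invertible, with $\|D^{-1}\|_\op\lesssim N$.

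For $\xi,\xi'\in W$, the two terms containing $\mathsf H$ cancel in the time derivative of $\la D^{-1}\mathsf M\xi,\mathsf M\xi'\ra$. Hence
\[
\la D^{-1}\mathsf M\xi,\mathsf M\xi'\ra=\la D^{-1}\xi,\xi'\ra+O\big(N^CR^{-J}|\xi||\xi'|\big).
\]
For large $A_0$, it follows that $\mathsf M$ is invertible on $W$, with inverse bounded by $N^C$.

Put $y=\mathsf M^{-1}(u-\mathsf u)$. The terms containing $\mathsf H$ cancel in $\dot y$. So, as long as $|y|\le1$,
\[
|\dot y|\le N^C\big(|y|^2+R^{-J}\big),\qquad y(0)=0 .
\]
Since $T\le N$, a continuity argument shows that for large $A_0$
\begin{equation}\label{Path}
\sup_{t\le\tau_*T}|u(t)-\mathsf u(t)|\le N^{-1}\quad\text{on }\mathcal E .
\end{equation}

\medskip
{\it Step 4: conclusion.} Let $J'=\lceil2\log N/\log R\rceil$ and $\mathsf u'=\sum_{j\le J'}v_j$. We take $A_0$ large enough that $J\ge J'$. By \eqref{Geo}, $\E|\mathsf u-\mathsf u'|^2\lesssim N^{-3}$.

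Gaussian hypercontractivity states that a polynomial of degree $n$ satisfies $\|f\|_{L^4}\le3^{n/2}\|f\|_{L^2}$. So $\E|\mathsf u'|^4\le N^C$. Conservation of energy gives $|u(t)|^2\le2H(u(0))+CN$, so also $\E|u(t)|^4\le N^C$. These two exponents depend on neither $A_1$ nor $A_0$.

We choose $A_1$ so large that $\E[\mathbf 1_{\mathcal E^c}|u-\mathsf u'|^2]\lesssim N^{-2}$, and then choose $A_0$ as in Step 3. With \eqref{Path}, this gives $\E|u(t)-\mathsf u'(t)|^2\lesssim N^{-2}$.

By Cauchy's estimates, $\E\,\mathsf u'(t)\mathsf u'(t)^\top$ differs from the value of $\cC^{12}(t,t)$ at $z=(1,1)$ by $O(R^{-J'})$ in operator norm. By \eqref{Close} and Lemma \ref{TwoL}, this value is the multiplier $e(\lambda^2t)$ up to $O(\lambda^{3/5})$. Hence
\[
\big\|\E\,u(t)u(t)^\top-e(\lambda^2t)\big\|_\op\lesssim\lambda^{3/5}.
\]
Taking diagonal entries in the Fourier basis proves Theorem \ref{Main}.\qed

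\section{The proof of equipartition}

We now prove Theorem \ref{Equi}. By Lemma \ref{Coll}, the solution is continuous in $\tau$ with values in $C^1$. Taking $\chi=1/e$ in \eqref{Weak} gives the $H$-theorem
\begin{equation}\label{HT}
\frac d{d\tau}\int(e-1-\log e)\,d\theta=-\sum_d\frac{w_d^2}{2\,d!}\int\Big(\sum\frac{\Omega_j}{e_j}\Big)^2\prod e_j\,d\nu_d .
\end{equation}
On each set $\mathcal K_L$, the integral on the left is comparable to $\|e-1\|_{L^2}^2$.

\medskip
{\it Step 1: the coefficients near equilibrium.} Since $\partial_t\cJ_1=i\cJ_\Omega$, an integration by parts gives $B[1]=\Omega A[1]$. The continuous function $A[1]$ is strictly positive. Indeed, for each $\theta$ we obtain a regular resonance in \eqref{WKE2} by taking $\theta_1=\theta$ and the other variables in pairs $(\alpha,-\alpha)$ with $\cos\alpha\ne\cos\theta$.

For $e\in\mathcal K_L$ we have
\[
\|A[e]-A[1]\|_{C^1}+\|B[e]-B[1]\|_{C^1}\lesssim_L\|e-1\|_{L^2}.
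\]
To see this, put a factor $\cJ_{e-1}$ and one other factor in $\ell^2$. By Lemma \ref{Disp}(d), eleven further factors times the weight $1+|n|+|t|$ are $O_L(\la t\ra^{-7/4})$.

The odd function $B[e]$ vanishes at $0$ and $\pi$. So $b=B[e]/\Omega$ satisfies $|b-A[1]|\lesssim_L\|e-1\|_{L^2}$, and $\Omega b'=B[e]'-\Omega'b$. Thus, if $\|e-1\|_{L^2}$ is small in terms of $L$,
\begin{equation}\label{Coef}
C^{-1}\le A[e],\,b\le C,\qquad|A[e]'|+|\Omega b'|\le C,
\end{equation}
where $C$ depends only on $U$.

\medskip
{\it Step 2: global existence.} With $y=\Omega e'$ and $A=A[e]$, equation \eqref{WKE} gives
\begin{align*}
\partial_\tau e&=\Omega^2(A-be),\\
\partial_\tau y&=\Omega^2\big(-by+2\Omega'(A-be)+\Omega A'-\Omega b'e\big).
\end{align*}
Suppose that \eqref{Coef} holds. The first equation keeps $e$ between $\min(M^{-1},C^{-2})$ and $\max(M,C^2)$. The second then keeps $|y|$ below a constant times $M$. So $e(\tau)\in\mathcal K_{C'M}$, where $C'\ge1$ depends only on $U$.

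Take $L=2C'M$. While $e(\tau)\in\mathcal K_L$, \eqref{HT} gives $\|e(\tau)-1\|_{L^2}\lesssim_L\eta$, so \eqref{Coef} holds if $\eta$ is small. By continuity, $e(\tau)$ never leaves $\mathcal K_{C'M}$. Proposition \ref{Life} gives $\tau_{\max}=\infty$.

\medskip
{\it Step 3: convergence.} The right side of \eqref{HT} tends to zero along some sequence $\tau_n\to\infty$. The odd functions $\Omega/e(\tau_n)$ are uniformly Lipschitz, so a subsequence converges uniformly to an odd Lipschitz function $\psi$. Then $\sum\psi(\theta_j)=0$ on the support of $\nu_m$.

Take two triples with the same $\sum\theta_j$ and the same $\sum\Omega_j$. The first triple, the negative of the second, and suitable pairs $(\alpha,-\alpha)$ form a regular resonance. So $\psi(\theta_1)+\psi(\theta_2)+\psi(\theta_3)$ depends only on these two sums.

Differentiating along the level curves, we find that for almost every triple the vector $(\psi'(\theta_j))_j$ lies in the span of $(1,1,1)$ and $(\Omega'(\theta_j))_j$. Fixing two of the three points gives $\psi'=\gamma\Omega'+\gamma'$ almost everywhere, for constants $\gamma,\gamma'$. Since $\psi$ is periodic and odd, $\psi=\gamma\Omega$.

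Thus $e(\tau_n)$ converges boundedly almost everywhere to a constant, which equals $1$ because $\int e=1$. By the monotonicity in \eqref{HT}, $e(\tau)\to1$ in $L^2$ as $\tau\to\infty$. The last assertion of Theorem \ref{Equi} now follows from Theorem \ref{Main}.\qed

\end{document}
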